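\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amssymb,mathtools,esint,a4wide}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\divo}{div}
\DeclareMathOperator*{\osc}{osc}

\title[Good measures for quasilinear equations]{Good measures for quasilinear elliptic equations with general absorption}
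\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Dirichlet problem for
\[ -\divo(|Du|^{p-2}Du)+g(u)=\mu, \]
where $2-1/n<p<n$ and $g$ is any continuous nondecreasing nonlinearity. We characterize the nonnegative measures for which a solution exists, and we compute the largest such measure below a given one. For $g(u)=e^u-1$ and integer $p$, an $(n-p)$-rectifiable measure admits a solution if and only if its density is at most $p^{p-1}|\mathbb S^{p-1}|$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the solvability of
\begin{equation}\label{main.eq}
\left\{
\begin{aligned}
-\Delta_p u+g(u)&=\mu &&\text{in }\Omega,\\
u&=0&&\text{on }\partial\Omega .
\end{aligned}
\right.
\end{equation}
Here $\Omega\subset\R^n$, $n\ge2$, is a bounded domain, $\Delta_pu=\divo(|Du|^{p-2}Du)$, and $\mu$ is a finite nonnegative Borel measure on $\Omega$, extended by zero to $\R^n$. A strong absorption $g$ can destroy a concentrated source, and then \eqref{main.eq} has no solution. Following Brezis, Marcus and Ponce \cite{BMP}, one calls $\mu$ \emph{good} if a solution exists. The basic problem of the theory is to describe the good measures.

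For $p=2$ this problem goes back to B\'enilan and Brezis \cite{BB}. Baras and Pierre \cite{BP} solved it for powers in terms of Bessel capacities. For $g(u)=e^u-1$ in the plane, V\'azquez \cite{Vaz} proved that $\mu$ is good exactly when none of its atoms exceeds $4\pi$. In higher dimensions Bartolucci, Leoni, Orsina and Ponce \cite{BLOP} showed that $\mu\le4\pi\cH^{n-2}$ is sufficient, and Ponce \cite{Pon} showed that it is not necessary. For general $g$, it is proved in \cite{BMP} that there is a largest good measure $\mu^*\le\mu$, the \emph{reduced measure}. The description of good measures for nonlinearities of exponential type is raised there as an open problem.

Much less is known for $p\ne2$, where there is no Green representation and no duality. Bidaut-V\'eron \cite{BV} obtained removability and existence results for powers. Bidaut-V\'eron, Nguyen and V\'eron \cite{BVNV} gave sufficient conditions by means of Wolff potentials: a capacitary one for powers, and the smallness of a fractional maximal function of $\mu$ for exponentials. Wolff potential estimates determine a solution only up to a multiplicative constant. They therefore cannot locate the threshold when $g$ grows exponentially. For $p\neq2$ and $p<n$, we are not aware of an earlier necessary and sufficient condition for general $g$, or of an analog of the constant $4\pi$.

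We give such a condition for every $g$, together with a formula for $\mu^*$.

\subsection{Assumptions and main result}
Throughout the paper we assume that
\begin{equation}\label{ass}
2-1/n<p<n,\qquad g:[0,\infty)\to[0,\infty)\ \text{ is continuous and nondecreasing},\qquad g(0)=0 .
\end{equation}
We write $A(\xi)\coloneqq|\xi|^{p-2}\xi$ and $T_k(s)\coloneqq\max\{-k,\min\{s,k\}\}$. A finite signed measure $\sigma$ splits as $\sigma=\sigma_d+\sigma_c^+-\sigma_c^-$. The part $\sigma_d$ is diffuse, that is, it vanishes on sets of zero $p$-capacity, and $\sigma_c^+-\sigma_c^-$ is carried by such a set. We use the following notion of Dal Maso, Murat, Orsina and Prignet \cite[Definition 2.29]{DMOP}.

\begin{definition}\label{def.ren}
A function $u$ is a renormalized solution with datum $\sigma$ if $u\in W^{1,s}_0(\Omega)$ for $1\le s<n(p-1)/(n-1)$, and for every $k>0$ we have $T_ku\in W^{1,p}_0(\Omega)$ and
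\begin{equation}\label{ren}
\int_\Omega A(DT_ku)\cdot D\varphi\,dx=\int_\Omega\varphi\,d\sigma_k,\qquad \sigma_k\coloneqq\sigma_d\res\{|u|<k\}+\gamma_k^+-\gamma_k^-,
\end{equation}
for all $\varphi\in W^{1,p}_0(\Omega)\cap L^\infty(\Omega)$. Here $\gamma_k^\pm\ge0$ are diffuse measures carried by $\{u=\pm k\}$ that converge narrowly to $\sigma_c^\pm$.
\end{definition}

Such a solution exists by \cite[Theorem 3.1]{DMOP}. It is unique by a recent theorem of Hara \cite[Theorem 1]{Hara}; for $p>2$ and more general operators see De Filippis, Kuusi and Mingione \cite{DKM}. We denote it by $\cS\sigma$. A measure $\mu\ge0$ is \emph{good} if there is a function $u\ge0$ with $g(u)\in L^1(\Omega)$ and $u=\cS(\mu-g(u)\,dx)$.

Let $\mu\neq0$, and let $v$ be the $p$-superharmonic representative of $\cS\mu$. It solves the problem without absorption, and it is positive in $\Omega$. For $x\in\Omega$, with $d(x)\coloneqq\dist(x,\partial\Omega)$, we set
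\begin{equation}\label{def.T}
m(x,r)\coloneqq\inf_{B_r(x)}v,\qquad
\cT(x,\lambda)\coloneqq\int_0^{d(x)/2}\frac{g(\lambda\, m(x,r))}{m(x,r)^{p-1}}\,r^{p-1}\,dr ,
\end{equation}
and
\begin{equation}\label{def.h}
h_*(x)\coloneqq\sup\big\{\lambda^{p-1}:\ 0\le\lambda\le1,\ \cT(x,\lambda)<\infty\big\}.
\end{equation}
These are Borel functions of $x$. Moreover $h_*(x)=1$ whenever $v(x)<\infty$. Our main result is the following.

\begin{theorem}\label{main.thm}
Assume \eqref{ass}, and let $h:\Omega\to[0,1]$ be a Borel function. Then
\[ h\mu\ \text{ is good}\quad\Longleftrightarrow\quad h\le h_*\ \ \mu\text{-a.e.} \]
In particular, $\mu$ is good if and only if, for $\mu$-a.e.\ $x$,
\[ \cT(x,\lambda)<\infty\qquad\text{for every }\lambda\in(0,1), \]
and $\mu^*=h_*\mu$ is the largest good measure below $\mu$.
\end{theorem}

For the exponential, the test depends only on an upper Lelong number of $v$. We write $|\mathbb S^{p-1}|$ for the area of the unit sphere of $\R^p$ when $p$ is an integer.

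\begin{corollary}\label{cor.exp}
Let $g(s)=e^s-1$ and $\ell(x)\coloneqq\limsup_{r\to0}m(x,r)/\log(1/r)\in[0,\infty]$.
\begin{itemize}
\item[(i)] The measure $\mu$ is good if and only if $\ell\le p$ holds $\mu$-a.e., and $\mu^*=\min\{1,(p/\ell)^{p-1}\}\,\mu$.
\item[(ii)] Let $p$ be an integer and $\mu=\theta\,\cH^{n-p}\res\Sigma$, where $\Sigma$ is countably $(n-p)$-rectifiable. Then
\[ \mu^*=\min\big\{\theta,\ p^{p-1}|\mathbb S^{p-1}|\big\}\,\cH^{n-p}\res\Sigma . \]
\end{itemize}
\end{corollary}

The constant in (ii) is $4\pi$ for $p=2$ and $36\pi$ for $p=3$. If $g$ is doubling, the function $v$ can be eliminated from the criterion. Set
\begin{equation}\label{def.W}
\omega_\mu(x,r)\coloneqq\left[\frac{\mu(\overline{B_r(x)})}{r^{n-p}}\right]^{1/(p-1)},\qquad
\W_\mu(x;r,R)\coloneqq\int_r^R\omega_\mu(x,\rho)\,\frac{d\rho}{\rho}.
\end{equation}

\begin{corollary}\label{cor.doub}
If $g(2s)\le c\,g(s)$ for all large $s$, then $\mu^*=\mu\res E$, where
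\[ E\coloneqq\left\{x\in\Omega\cap\supp\mu:\ \int_0^{1/2}\frac{g(\W_\mu(x;r,1))}{\W_\mu(x;r,1)^{p-1}}\,r^{p-1}\,dr<\infty\right\}. \]
\end{corollary}

\begin{remark}
Theorem \ref{main.thm}, applied to $\mu=\max\{\mu_1,\mu_2\}$, shows that the maximum of two good measures is good, and so is every nonnegative measure below it. Hence the good measures form a convex set, although the operator has no superposition principle.
\end{remark}

\begin{remark}
We do not treat $1<p\le2-1/n$. Also, for $p\ne2$ and unrectifiable $\mu$, we do not determine the best constant $c$ such that $\mu\le c\,\cH^{n-p}$ implies $\ell\le p$.
\end{remark}

\subsection{Technical novelties}
The form of \eqref{def.T} comes from regarding $g(u)/u^{p-1}$ as a Schr\"odinger potential, an idea used for $p=2$ by Dynkin and Kuznetsov \cite{DK}. To turn it into an exact criterion we need two estimates that lose no constant factor in the argument of $g$.

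For the necessity, we show that a solution with datum $h\mu$ is asymptotic to $h(x)^{1/(p-1)}v$ at $\mu$-a.e.\ pole $x$ of $v$ (Proposition \ref{prop.ratio}). For harmonic potentials, limits of this kind are due to Doob \cite{Doob}. For $p$-superharmonic functions at an atom, see \cite{LMQZ}. We start from the finite energy of the quotient of two solutions, which appears in \cite[Lemma 6]{Hara} and \cite{DKM}, and we work at record radii as in \cite{DKM}. For uniqueness it suffices to find one sequence of favorable radii, but the test \eqref{def.T} involves all radii. We obtain all of them by distributing the energy over the scales with a Riesz potential. This shows that the unfavorable radii change the quotient only by a summable amount.

For the sufficiency, we prove the level set inequality
\[ |\{w>(1+\eps)s\}|\le c_\eps\, s^{1-p}\int\dist(x,\{w\le s\})^p\,d\nu(x),\qquad w=\cS\nu , \]
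for every $\eps>0$ and all large $s$ (Lemma \ref{lem.level}). It is a quantitative form of the domination principle, and it takes the place of Jensen's inequality for the Green operator.

Section \ref{sec2} collects known facts. Section \ref{sec3} contains estimates for the problem without absorption, and Section \ref{sec4} compares it with \eqref{main.eq}. Theorem \ref{main.thm} and its corollaries are proved in Section \ref{sec5}.

\section{Preliminaries}\label{sec2}

\subsection{Notation}
Constants $c\ge1$ depend only on $n$ and $p$, unless other arguments are indicated. Constants $C$ may also depend on the measures and on a fixed point $x$, but never on a scale or on an index that tends to infinity. We write $(f)_B=\fint_Bf\,dy$ for the average over a ball $B$, and
\[ \cB(\xi,\zeta)\coloneqq(A(\xi)-A(\zeta))\cdot(\xi-\zeta). \]
This function is continuous, $p$-homogeneous, and positive for $\xi\ne\zeta$. By \eqref{ass} we can fix an exponent $q=q(n,p)$ with
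\begin{equation}\label{def.q}
\max\{1,p-1\}<q<\frac{n(p-1)}{n-1}.
\end{equation}

\subsection{Stability and existence}
We recall the stability theorem \cite[Theorem 3.4]{DMOP}, combined with uniqueness. Let $\sigma_d=f-\divo G$ and $\sigma^j=f_j-\divo G_j+\gamma_j^+-\gamma_j^-$. Suppose that $f_j\rightharpoonup f$ in $L^1$, that $G_j\to G$ in $L^{p'}$ with $\divo G_j$ bounded as measures, and that $0\le\gamma_j^\pm\to\sigma_c^\pm$ narrowly. Then $\cS\sigma^j\to\cS\sigma$ in measure. We use two special cases, where $\{\phi_j\}$ is a sequence of standard mollifiers.
\begin{itemize}
\item[(S1)] If $\sigma^j\to\sigma$ in total variation, then $\cS\sigma^j\to\cS\sigma$ in measure.
\item[(S2)] If $\sigma$ has compact support in $\Omega$ and $f_j\to f$ in $L^1(\Omega)$, then $\cS(\sigma*\phi_j+f_j)\to\cS(\sigma+f)$ in measure.
\end{itemize}
For bounded data, $\cS\sigma$ is the usual weak solution. The weak comparison principle, (S2) and (S1) therefore give
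\begin{equation}\label{order}
\sigma\le\sigma'\quad\Longrightarrow\quad\cS\sigma\le\cS\sigma' .
\end{equation}
The next lemma is a standard monotone approximation; compare \cite{BVNV}.

\begin{lemma}\label{lem.exist}
Let $0\le\nu_1\le\nu_2\le\dots$ have compact supports in $\Omega$ and converge to $\nu$ in total variation. If $g(\cS\nu_i)\in L^1(\Omega)$ for every $i$, then $\nu$ is good.
\end{lemma}

\begin{proof}
Let $g_k(s)\coloneqq\min\{g(s_+),k\}$, and let $u_{i,k,j}\in W^{1,p}_0(\Omega)$ solve $-\Delta_pu+g_k(u)=\nu_i*\phi_j$. These functions are nondecreasing in $i$ and nonincreasing in $k$, and they satisfy
\[ 0\le u_{i,k,j}\le\cS(\nu_i*\phi_j),\qquad\int_\Omega g_k(u_{i,k,j})\,dx\le\nu(\Omega). \]
They are bounded in $W^{1,q}_0(\Omega)$ by \cite{BG}. Along a diagonal subsequence in $j$ they converge a.e.\ to functions $u_{i,k}$, and (S2) gives $u_{i,k}=\cS(\nu_i-g_k(u_{i,k}))$.

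As $k\to\infty$ we have $u_{i,k}\downarrow u_i$. Since $g_k(u_{i,k})\le g(\cS\nu_i)$, we also have $g_k(u_{i,k})\to g(u_i)$ in $L^1(\Omega)$. By (S1), $u_i=\cS(\nu_i-g(u_i))$, and $\int_\Omega g(u_i)\,dx\le\nu(\Omega)$. Finally $u_i\uparrow u\le\cS\nu$ and $g(u_i)\to g(u)$ in $L^1(\Omega)$ by monotone convergence. Another use of (S1) gives $u=\cS(\nu-g(u))$.
\end{proof}

\subsection{Superharmonic functions}
For $\nu\ge0$ we always take the $p$-superharmonic representative of $\cS\nu$; see \cite{DMOP}. A $p$-superharmonic function is quasicontinuous and equals its essential lower limit at every point. If it is locally bounded, it belongs to $W^{1,p}_{\rm loc}$. For these facts and the next two estimates we refer to \cite{HKM}.

If $w\ge0$ is $p$-superharmonic in $B_{10r}(x)$, the weak Harnack inequality gives
\begin{equation}\label{WH}
\fint_{B_r(x)}w\,dy\le c\inf_{B_r(x)}w,\qquad\text{and hence}\qquad\inf_{B_{r/2}(x)}w\le c\inf_{B_r(x)}w .
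\end{equation}
The exponent $1$ is admissible by \eqref{ass}. A nonnegative weak subsolution $z$ in $B_{2r}$ satisfies
\begin{equation}\label{SUP}
\operatorname*{ess\,sup}_{B_r}z\le c\fint_{B_{2r}}z\,dy .
\end{equation}
This applies to $z=(b-w)_+$ whenever $w$ is $p$-superharmonic and $b\in\R$.

Let $w\ge0$ be $p$-superharmonic in $B_{3r}(x)$, with Riesz measure $\nu=-\Delta_pw$. Kilpel\"ainen and Mal\'y \cite[Theorem 1.6]{KM94} proved that
\begin{equation}\label{KM}
c^{-1}\W_\nu(x;0,r)\le w(x)\le c\inf_{B_r(x)}w+c\,\W_\nu(x;0,2r).
\end{equation}
If $w\ge0$ is $p$-superharmonic in $B_{10r}(x)$, the lower bound at the points of $B_r(x)$ yields
\begin{equation}\label{KMlow}
\omega_\nu(x,r)\le c\inf_{B_r(x)}w .
\end{equation}
We also use the global bound \cite[Theorem 2.1]{PV}
\begin{equation}\label{PV}
\cS\nu(x)\le c\,\W_\nu(x;0,2\operatorname{diam}\Omega).
\end{equation}

Finally, we need the following compactness property \cite[Theorem 1.17]{KM92}, \cite[Theorem 3.1]{TW}. A sequence of $p$-superharmonic functions that is locally bounded from below and bounded in $L^1_{\rm loc}$ has a subsequence converging a.e.\ to a $p$-superharmonic function. Along this subsequence the Riesz measures converge weakly to the Riesz measure of the limit.

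\section{Estimates for the reference problem}\label{sec3}

\subsection{Gradient bounds below the natural exponent}

\begin{lemma}\label{lem.grad}
Let $u=\cS\sigma$ and $B_R=B_R(x)\Subset\Omega$. Then $\Psi(r)\coloneqq r(\fint_{B_r}|Du|^q\,dy)^{1/q}$ satisfies
\[ \Psi(r)\le c\Big(\frac rR\Big)^{1/2}\Psi(R)+c\sup_{r\le\rho\le R}\Big(\frac r\rho\Big)^{1/2}\omega_{|\sigma|}(x,\rho),\qquad0<r\le R . \]
\end{lemma}

\begin{proof}
Let $z=T_ku$, and let $\bar z\in z+W^{1,p}_0(B_\rho)$ be $p$-harmonic in $B_\rho$. For every $\eps\in(0,1)$,
\[ \left(\fint_{B_\rho}|Dz-D\bar z|^q\,dy\right)^{1/q}\le\eps\left(\fint_{B_\rho}|Dz|^q\,dy\right)^{1/q}+c(\eps)\left[\frac{|\sigma_k|(B_\rho)}{\rho^{n-1}}\right]^{1/(p-1)}. \]
For $p\ge2$ this is \cite[Lemma 2]{KMguide}. For $p<2$ it follows from \cite[Lemma 4.1]{SYZ} with $a\equiv0$ and Young's inequality; see also \cite{DM}. These results are stated for bounded data. Their proofs use only bounded test functions in $W^{1,p}_0(B_\rho)$, so they apply to \eqref{ren}.

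We combine this with the Lipschitz estimate $\sup_{B_{\rho/2}}|D\bar z|\le c\fint_{B_\rho}|D\bar z|\,dy$ and take $\eps=\delta^n$, where $\delta\in(0,1/2]$. Since $\limsup_k|\sigma_k|(B_\rho)\le|\sigma|(\overline{B_\rho})$, letting $k\to\infty$ gives
\[ \Psi(\delta\rho)\le c\,\delta\,\Psi(\rho)+c(\delta)\,\omega_{|\sigma|}(x,\rho). \]
Fix $\delta$ such that $c\delta\le\delta^{3/4}$, and iterate along the radii $\delta^iR$.
\end{proof}

\subsection{Dyadic scales}\label{sec.scales}
Let $v=\cS\mu$ and $x\in\Omega\cap\supp\mu$. For $j\ge0$ we set
\[ r_j\coloneqq2^{-j}\frac{\min\{d(x),1\}}{20},\qquad B_j\coloneqq B_{r_j}(x),\qquad m_j\coloneqq m(x,r_j), \]
\[ \omega_j\coloneqq\omega_\mu(x,r_j)>0,\qquad\omega_j^*\coloneqq\max_{0\le i\le j}2^{-(j-i)/2}\omega_i . \]
By \eqref{WH} and \eqref{KMlow},
\begin{equation}\label{sc1}
m_j\le m_{j+1}\le c\,m_j,\qquad\omega_j^*\le c\,m_j .
\end{equation}
Lemma \ref{lem.grad} gives the first of the following estimates. The second follows from it by Poincar\'e's inequality and telescoping of the averages of $v$:
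\begin{equation}\label{sc2}
\left(\fint_{B_j}|Dv|^q\,dy\right)^{1/q}\le C\,\frac{\omega_j^*}{r_j},\qquad m_j\le(v)_{B_j}\le C\sum_{i\le j}\omega_i^* .
\end{equation}
We will also use the Riesz potential $I(y)\coloneqq\int|y-z|^{1-n}\,d\mu(z)$, which is positive and finite a.e.

\begin{lemma}\label{lem.riesz}
For every $x\in\Omega\cap\supp\mu$ we have
\begin{equation}\label{sc3}
\fint_{B_j}I\,dy\le C\Big(\frac{\omega_j^*}{r_j}\Big)^{p-1}.
\end{equation}
If $0\le F\in L^1(\Omega)$, then for $\mu$-a.e.\ $x$
\begin{equation}\label{sc4}
\sum_{j\ge0}r_j^{1-n}\int_{B_j}\frac FI\,dy<\infty .
\end{equation}
\end{lemma}

\begin{proof}
Since $\fint_{B_j}|y-z|^{1-n}\,dy\le c\max\{r_j,|z-x|\}^{1-n}$, the left-hand side of \eqref{sc3} is at most $C+c\sum_{i\le j}(\omega_i/r_i)^{p-1}$. Now \eqref{sc3} follows from $\omega_i/r_i\le2^{-(j-i)/2}\omega_j^*/r_j$.

The sum in \eqref{sc4} is at most $c\int_\Omega F(y)I(y)^{-1}|x-y|^{1-n}\,dy$. By Fubini's theorem, the integral of this function with respect to $d\mu(x)$ is $c\int_\Omega F\,dy<\infty$.
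\end{proof}

\subsection{A level set inequality}
For a lower semicontinuous function $w$ on an open set, we denote by $R^w_s(x)$ the distance from $x$ to $\R^n\setminus\{w>s\}$.

\begin{lemma}\label{lem.dom}
For every $\eps\in(0,1)$ there is $\eta=\eta(n,p,\eps)\in(0,1/2)$ with the following property. Let $w\ge0$ be $p$-superharmonic in $B_{1/\eta}(0)$, with Riesz measure $\nu$, and put $l\coloneqq1+\eps/2$. If $R^w_l(0)=1$ and
\begin{equation}\label{small}
\int_{B_r(0)}(R^w_1)^p\,d\nu\le\eta|B_r|\qquad\text{for }0<r\le1/\eta,
\end{equation}
then $w(0)\le1+\eps$.
\end{lemma}

\begin{proof}
Suppose that $w_j$ and $\nu_j$ satisfy the assumptions with $\eta_j\to0$, and that $w_j(0)>1+\eps$. Each $w_j$ takes a value at most $l$ on $\partial B_1$. By \eqref{WH} the sequence is bounded in $L^1_{\rm loc}(\R^n)$. We may thus assume that $w_j$ converges a.e.\ to a $p$-superharmonic function $w\ge0$ in $\R^n$, with Riesz measure $\nu$.

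If $w(z)>b$, then $w_j>b$ in a fixed neighborhood of $z$ for large $j$. Indeed, $w\ge b'>b$ near $z$ by lower semicontinuity, and \eqref{SUP} shows that $(b'-w_j)_+\to0$ uniformly near $z$. This has two consequences. With $b=l$ it gives $\min_{\overline{B_1}}w\le l$. With $b=1$ it shows that $R_1^{w_j}$ is locally bounded away from zero on the open set $O\coloneqq\{w>1\}$, so \eqref{small} gives $\nu(O)=0$.

We claim that $w\le l$ in $\R^n$. We first check that $w$ is bounded. If $O\ne\R^n$, $z\in O$ and $\rho=\dist(z,\R^n\setminus O)$, then \eqref{KM} and \eqref{WH} give
\[ w(z)\le c\inf_{B_{\rho/2}(z)}w\le c\inf_{B_{2\rho}(z)}w\le c . \]
If $O=\R^n$, then \eqref{KM} with large radii gives $w\le cl$. Hence $w\in W^{1,p}_{\rm loc}(\R^n)$.

We test the equation with $\varphi\min\{(w-l)_+/\delta,1\}$, where $0\le\varphi\in C^\infty_0(\R^n)$. This function vanishes $\nu$-a.e. Letting $\delta\to0$, we see that $(w-l)_+$ is a weak subsolution. Put $b_0\coloneqq\inf_{\R^n}w\le l$. By \eqref{SUP} and \eqref{WH},
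\[ \sup_{B_R}(w-l)_+\le c\fint_{B_{2R}}(w-b_0)\,dy\le c\Big(\inf_{B_{2R}}w-b_0\Big)\to0\qquad\text{as }R\to\infty . \]
This proves the claim.

Now $w_j-l$ is positive in $B_1$, so the claim gives $\inf_{B_{1/4}}(w_j-l)\to0$. Moreover $R^{w_j}_1\ge1/2$ in $B_{1/2}$, and \eqref{small} yields $\nu_j(B_r)\le c\eta_jr^n$ for $r\le1/2$. Applying \eqref{KM} to $w_j-l$ with $r=1/4$, we get $w_j(0)\to l$. This contradicts $w_j(0)>1+\eps$.
\end{proof}

\begin{lemma}\label{lem.level}
Let $\nu\ge0$ have compact support in $\Omega$, let $w=\cS\nu$, and let $\eps\in(0,1)$. Then for all sufficiently large $s$,
\[ |\{w>(1+\eps)s\}|\le c(\eps)\,s^{1-p}\int_\Omega(R^w_s)^p\,d\nu . \]
\end{lemma}

\begin{proof}
Let $\eta$ and $l$ be as in Lemma \ref{lem.dom}. By \eqref{PV}, the sets $\{w>s\}$ lie in a fixed compact subset of $\Omega$ for large $s$, and their measures tend to zero. Hence, for large $s$, every point $y$ with $w(y)>(1+\eps)s$ satisfies
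\[ 0<\rho\coloneqq R^w_{ls}(y)\le\eta\,d(y). \]
The function $s^{-1}w(y+\rho\,\cdot)$ violates the conclusion of Lemma \ref{lem.dom}, so it violates \eqref{small}. After scaling back, this says that the Hardy--Littlewood maximal function of the measure $s^{1-p}(R_s^w)^p\nu$ exceeds $\eta$ at $y$. The weak type $(1,1)$ inequality completes the proof.
\end{proof}

\section{Comparison estimates}\label{sec4}

Let $v=\cS\mu$ and $P\coloneqq\{v=\infty\}$. This set has Lebesgue measure zero.

\begin{proposition}\label{prop.ratio}
Let $h:\Omega\to[0,1]$ be a Borel function, let $0\le f\in L^1(\Omega)$, and suppose that $u\coloneqq\cS(h\mu-f\,dx)$ is nonnegative. Then for $\mu$-a.e.\ $x\in P$,
\[ \lim_{r\to0}\fint_{B_r(x)}\Big|\frac uv-h(x)^{1/(p-1)}\Big|\,dy=0 . \]
\end{proposition}

\begin{proof}
Put $\sigma\coloneqq h\mu-f\,dx$. By \eqref{order} we have $0\le u\le v$. We work with
\[ t\coloneqq\frac{1+u}{1+v}\in(0,1],\qquad Dt=\frac{Du-tDv}{1+v}. \]
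For $x\in P$ we have $m(x,r)\to\infty$, and $|t-u/v|\le1/v$. So it suffices to prove the assertion for $t$.

\textit{Step 1: The energy of the quotient.}
Let $u_k=T_ku$, $v_k=T_kv$ and $\tilde t_k=(1+u_k)/(1+v_k)$. We test the equation \eqref{ren} for $u_k$ with $\tilde t_k-1$, and the one for $v_k$ with $(\tilde t_k^{\,p}-1)/p$. Subtracting gives
\[ \int_\Omega\frac{\cB(Du_k,\tilde t_kDv_k)}{1+v_k}\,dx=\int_\Omega\big(A(Du_k)-\tilde t_k^{\,p-1}A(Dv_k)\big)\cdot D\tilde t_k\,dx\le|\sigma_k|(\Omega)+|\mu_k|(\Omega). \]
The right-hand side is bounded as $k\to\infty$. By Fatou's lemma,
\begin{equation}\label{energy}
e\coloneqq\frac{\cB(Du,tDv)}{1+v}\in L^1(\Omega).
\end{equation}

\textit{Step 2: Choice of the point and record scales.}
Since $|P|=0$, the differentiation theorem for measures shows that $\mu$-a.e.\ $x\in P$ belongs to $\supp\mu$ and satisfies
\begin{equation}\label{diff}
|\sigma-h(x)\mu|(\overline{B_r(x)})=o\big(\mu(\overline{B_r(x)})\big)\qquad\text{as }r\to0 .
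\end{equation}
We fix such a point at which \eqref{sc4} also holds for $F=e$, and we use the notation of Section \ref{sec.scales}. Set
\[ \tau\coloneqq h(x)^{1/(p-1)},\qquad a_j\coloneqq\frac{\omega_j^*}{m_j},\qquad E_j\coloneqq r_j^{1-n}\int_{B_{j-1}}\frac eI\,dy . \]
Then $a_j\le c$ by \eqref{sc1}, and $\sum_{j\ge1}E_j<\infty$. Lemma \ref{lem.grad}, \eqref{diff} and \eqref{sc2} give
\begin{equation}\label{grad.uv}
\left(\fint_{B_j}(|Du|+|Dv|)^q\,dy\right)^{1/q}\le C\,\frac{\omega_j^*}{r_j}.
\end{equation}
Poincar\'e's inequality then yields
\begin{equation}\label{osc.t}
\fint_{B_j}|t-(t)_{B_j}|\,dy\le Ca_j .
\end{equation}

Let $J\coloneqq\{j:\omega_j=\omega_j^*\}$ be the set of record scales. It contains $0$. If $j$ is the last element of $J$ not exceeding $i$, then $\omega_i^*=2^{-(i-j)/2}\omega_j$, and therefore
\begin{equation}\label{geom}
a_i\le2^{-(i-j)/2}a_j .
\end{equation}
Put $S_j\coloneqq\sum_{i\in J,\,i\le j}\omega_i$. By \eqref{sc2} we have $m_j\le CS_j$, and so $S_j\to\infty$. The Abel--Dini theorem gives
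\begin{equation}\label{diverge}
\sum_{j\in J}a_j\ge\frac1C\sum_{j\in J}\frac{\omega_j}{S_j}=\infty .
\end{equation}

\textit{Step 3: Record scales with small energy.}
We show that, along any sequence $j\to\infty$ in $J$,
\begin{equation}\label{rigid}
E_j/a_j\to0\quad\Longrightarrow\quad\fint_{B_{j-1}}|t-\tau|\,dy\to0 .
\end{equation}
Write $B=B_{j-1}$ and $\Lambda=\omega_j/r_j$. In this step, norms and convergence in measure refer to the normalized Lebesgue measure on $B$.

We have $\omega_{j-1}^*\le\sqrt2\,\omega_j$. By \eqref{grad.uv}, $(|Du|+|Dv|)/\Lambda$ is bounded in $L^q$. By \eqref{sc3} and \eqref{WH}, the functions $I/\Lambda^{p-1}$ and $(1+v)/m_j$ are bounded in $L^1$. Moreover,
\[ \fint_B\frac{\cB(Du/\Lambda,\,tDv/\Lambda)}{\big((1+v)/m_j\big)\big(I/\Lambda^{p-1}\big)}\,dy=\frac{m_j}{\Lambda}\fint_B\frac eI\,dy\le c\,\frac{E_j}{a_j}\to0 . \]
Hence the numerator tends to zero in measure. By strict monotonicity, $(Du-tDv)/\Lambda\to0$ in measure, and also in $L^1$ because $q>1$. Since $1+v\ge m_j/c$ on $B$, we obtain
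\[ \fint_B|t-(t)_B|\,dy\le c\,r_j\fint_B|Dt|\,dy\le c\,a_j\fint_B\frac{|Du-tDv|}{\Lambda}\,dy\to0 . \]
It follows that $(Du-(t)_BDv)/\Lambda\to0$ in measure. As $q>p-1$, this implies
\begin{equation}\label{flux}
\fint_B\big|A(Du)-(t)_B^{p-1}A(Dv)\big|\,dy=o(\Lambda^{p-1}).
\end{equation}

Take $\varphi\in C_0^\infty(B)$ with $0\le\varphi\le1$, $\varphi=1$ on $\overline{B_j}$ and $|D\varphi|\le c/r_j$. Note that $r_j^{n-1}\Lambda^{p-1}=\mu(\overline{B_j})$. The distributional equations for $u$ and $v$, together with \eqref{flux}, give
\[ \Big|\int\varphi\,d\sigma-(t)_B^{p-1}\int\varphi\,d\mu\Big|=o\big(\mu(\overline{B_j})\big). \]
Since $j\in J$, we have $\mu(\overline B)\le c\,\mu(\overline{B_j})$. So \eqref{diff} gives the same estimate with $h(x)$ in place of $(t)_B^{p-1}$. As $\int\varphi\,d\mu\ge\mu(\overline{B_j})$, we conclude that $(t)_B\to\tau$. This proves \eqref{rigid}.

\textit{Step 4: All scales.}
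Let $b_i\coloneqq\fint_{B_i}|t-\tau|\,dy$. By the inclusion $B_{i+1}\subset B_i$ and \eqref{osc.t},
\begin{equation}\label{steps}
b_{i+1}\le2^nb_i\qquad\text{and}\qquad b_{i+1}\le b_i+Ca_i .
\end{equation}
Fix $\eps>0$ and let $J_\eps\coloneqq\{j\in J:b_j>\eps\}$. By \eqref{rigid}, the quotients $E_j/a_j$ are bounded away from zero for large $j\in J_\eps$. Therefore
\[ \sum_{j\in J_\eps}a_j<\infty , \]
and \eqref{diverge} shows that $J\setminus J_\eps$ is infinite.

For large $k$, let $j=j(k)$ be the last element of $J\setminus J_\eps$ not exceeding $k$. Then $j(k)\to\infty$ as $k\to\infty$. Fix $N\in\mathbb N$. We use the first inequality in \eqref{steps} for at most $N$ steps starting from $j$, and the second one for the remaining steps. Every record scale in $(j,k]$ belongs to $J_\eps$, so \eqref{geom} yields
\[ b_k\le2^{nN}\eps+C\sum_{j+N\le i<k}a_i\le2^{nN}\eps+C2^{-N/2}+C\sum_{i\in J_\eps,\ i>j}a_i , \]
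where $C$ does not depend on $\eps$ or $N$. Letting $k\to\infty$, then $\eps\to0$, and then $N\to\infty$, we get $b_k\to0$. The limit along dyadic radii implies the full limit.
\end{proof}

\section{Proof of the main theorem}\label{sec5}

\subsection{Proof of Theorem \ref{main.thm}}
The first step proves the necessity, and the other three prove the sufficiency.

\textit{Step 1: Necessity.}
Let $u$ be a solution with datum $h\mu$, and put $f=g(u)\in L^1(\Omega)$. Since $h_*=1$ outside $P$, we only need to consider points of $P$. For $\mu$-a.e.\ $x\in P$, the conclusion of Proposition \ref{prop.ratio} holds, and so does \eqref{sc4} with $F=f$. Fix such a point, and let $0<\lambda<h(x)^{1/(p-1)}$.

For large $j$ we have $u\ge\lambda v\ge\lambda m_j$ on at least three quarters of $B_j$. By \eqref{sc3}, \eqref{sc1} and Chebyshev's inequality, we also have $I\le C(m_j/r_j)^{p-1}$ on at least three quarters of $B_j$. Hence
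\[ \frac{g(\lambda m_j)}{m_j^{p-1}}\,r_j^p\le C\,r_j^{1-n}\int_{B_j}\frac fI\,dy , \]
and the left-hand side is summable in $j$. For $r_j\le r\le r_{j-1}$ we have $m_j/c\le m(x,r)\le m_j$. Thus $\cT(x,\lambda)<\infty$, and it follows that $h(x)\le h_*(x)$.

\textit{Step 2: Integrability on a compact piece.}
Let $K\subset\Omega$ be compact, suppose that $\cT(\cdot,\lambda)$ is bounded on $K$, and let $w\coloneqq\cS(\mu\res K)$. We claim that
\begin{equation}\label{piece}
g\Big(\frac{\lambda w}{1+\eps}\Big)\in L^1(\Omega)\qquad\text{for every }\eps\in(0,1).
\end{equation}
By \eqref{order} we have $w\le v$, and so $R^w_s\le R^v_s$. Since $|\{v>s\}|\to0$, we can choose $s_0$ such that, for $s\ge s_0$, Lemma \ref{lem.level} applies to $w$ and $R_s^v\le d/100$ on $K$.

Let $x\in K$, $s\ge s_0$ and $R\coloneqq R^v_s(x)>0$. Then $m(x,R)\ge s\ge m(x,2R)$. By \eqref{WH}, we have $s\le m(x,r)\le cs$ for $R/2\le r\le R$. Therefore
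\[ s^{1-p}R^v_s(x)^p\le c\int_0^{d(x)/2}\chi_{\{m(x,r)\ge s\}}\,\frac{r^{p-1}}{m(x,r)^{p-1}}\,dr , \]
which is trivially true also when $R=0$. Set $G(s)\coloneqq g(\lambda s)$. Lemma \ref{lem.level} and Fubini's theorem give
\begin{align*}
\int_\Omega g\Big(\frac{\lambda w}{1+\eps}\Big)dx&=\int_0^\infty|\{w>(1+\eps)s\}|\,dG(s)\\
&\le G(s_0)|\Omega|+c(\eps)\int_K\int_{s_0}^\infty s^{1-p}R_s^v(x)^p\,dG(s)\,d\mu(x)\\
&\le G(s_0)|\Omega|+c(\eps)\int_K\cT(x,\lambda)\,d\mu(x)<\infty .
\end{align*}

\textit{Step 3: Finitely many pieces.}
Let $K_1,\dots,K_N\subset\Omega$ be disjoint compact sets, and let $0<\tau_k<\lambda_k$. Suppose that $\cT(\cdot,\lambda_k)$ is bounded on $K_k$ for each $k$. We claim that
\begin{equation}\label{pieces}
g(\cS\nu)\in L^1(\Omega),\qquad\text{where}\quad\nu\coloneqq\sum_{k=1}^N\tau_k^{p-1}\,\mu\res K_k .
\end{equation}
Choose disjoint open sets $U_k$ with $K_k\subset U_k\Subset\Omega$, and open sets $U_k'$ with $K_k\subset U'_k\Subset U_k$. By \eqref{PV}, for large $j$ we have $\cS(\nu*\phi_j)\le C$ outside $\bigcup_kU_k'$.

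In $U_k$, the functions $\cS(\nu*\phi_j)$ and $C+\tau_k\cS((\mu\res K_k)*\phi_j)$ are weak solutions of the same equation, and they are ordered near $\partial U_k$. The weak comparison principle and (S2) give
\[ \cS\nu\le C+\max_{k}\tau_k\,\cS(\mu\res K_k)\qquad\text{a.e.\ in }\Omega . \]
For small $\eps>0$ we have $C+\tau_ks\le\lambda_ks/(1+\eps)$ for all large $s$. So \eqref{pieces} follows from \eqref{piece}.

\textit{Step 4: Exhaustion and conclusion.}
Assume that $h\le h_*$ holds $\mu$-a.e. The simple functions $h_i\coloneqq(1-2^{-i})2^{-i}\lfloor2^ih\rfloor$, $i\ge1$, increase to $h$. For each nonzero value $\tau^{p-1}$ of $h_i$, choose $\lambda$ with
\[ \tau^{p-1}<\lambda^{p-1}<\frac{\tau^{p-1}}{1-2^{-i}} . \]
On $\{h_i=\tau^{p-1}\}$ we have $h>\lambda^{p-1}$, so $\cT(\cdot,\lambda)$ is finite $\mu$-a.e.\ on this set.

By inner regularity, there is a compact set $F_i\subset\Omega$ with $\mu(\Omega\setminus F_i)<2^{-i}$ that meets each level set of $h_i$ in a compact set, on which the corresponding function $\cT(\cdot,\lambda)$ is bounded. The measures
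\[ \nu_i\coloneqq h_i\,\mu\res\bigcap_{k\ge i}F_k \]
increase to $h\mu$, and each of them has the form \eqref{pieces}. By Lemma \ref{lem.exist}, $h\mu$ is good.

Every nonnegative measure below $\mu$ is of the form $h\mu$ with $0\le h\le1$. The last assertions of the theorem follow. \qed

\subsection{Proof of Corollary \ref{cor.exp}}
The proof is divided into four steps.

\textit{Step 1: Proof of {\rm(i)}.}
If $\lambda\ell(x)<p$, then $e^{\lambda m(x,r)}\le r^{\delta-p}$ for some $\delta>0$ and all small $r$. Hence $\cT(x,\lambda)<\infty$.

If $\lambda\ell(x)>p$, choose $\lambda'<\lambda$ with $\lambda'\ell(x)>p$. There are $\delta>0$ and radii $\rho_k\to0$ with $e^{\lambda'm(x,\rho_k)}\ge\rho_k^{-p-\delta}$. Since $g(\lambda s)s^{1-p}\ge e^{\lambda's}$ for large $s$, the part of the integral \eqref{def.T} over $(0,\rho_k)$ is at least $\rho_k^{-\delta}/p$. Hence $\cT(x,\lambda)=\infty$.

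Thus $h_*=\min\{1,(p/\ell)^{p-1}\}$, and (i) follows from Theorem \ref{main.thm}. For (ii), we note that $2\le p\le n-1$. It remains to prove that
\begin{equation}\label{lelong}
\ell(x)=\kappa\coloneqq\left(\frac{\theta(x)}{|\mathbb S^{p-1}|}\right)^{1/(p-1)}\qquad\text{for }\mu\text{-a.e.\ }x .
\end{equation}

\textit{Step 2: Blow-up.}
For $\mu$-a.e.\ $x$ we have $0<\theta(x)<\infty$, and there is an $(n-p)$-dimensional linear subspace $L$ such that
\[ r^{p-n}\mu(x+r\,\cdot)\rightharpoonup\theta(x)\cH^{n-p}\res L\qquad\text{as }r\to0 ; \]
see \cite[Theorem 2.83]{AFP}. Fix such a point, and set $v_r(y)\coloneqq v(x+ry)-(v)_{B_r(x)}$. The Riesz measure of $v_r$ is $r^{p-n}\mu(x+r\,\cdot)$. Since $\omega_\mu(x,\cdot)$ is bounded, Lemma \ref{lem.grad} gives
\begin{equation}\label{blow}
\left(\fint_{B_R(0)}|Dv_r|^q\,dy\right)^{1/q}\le\frac CR\qquad\text{for }0<R\le\frac{d(x)}{2r}.
\end{equation}
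So $v_r$ is bounded in $W^{1,q}_{\rm loc}(\R^n)$, and it is locally bounded from below by \eqref{SUP}. Every sequence $r\to0$ has a subsequence along which $v_r$ converges, a.e.\ and in $L^1_{\rm loc}$, to a $p$-superharmonic function $V$ with $-\Delta_pV=\theta(x)\cH^{n-p}\res L$.

We apply Lemma \ref{lem.grad} on balls centered at $z\in L$, with outer radius $R\ge|z|$, and bound its first term by \eqref{blow}. Letting $r\to0$ and then $R\to\infty$, we get $(\fint_{B_\rho(z)}|DV|^q\,dy)^{1/q}\le C/\rho$ for all $z\in L$ and $\rho>0$. Since $V$ is $p$-harmonic outside $L$, the interior Lipschitz estimate gives
\[ |DV|\le C/\varrho,\qquad\varrho\coloneqq\dist(\cdot,L). \]

\textit{Step 3: Identification of the limit.}
The function $\Gamma\coloneqq-\kappa\log\varrho$ has the same Riesz measure as $V$. We show that $Z\coloneqq V-\Gamma$ is constant. The field $X\coloneqq A(DV)-A(D\Gamma)$ is divergence free in $\R^n$, and
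\[ |DZ|\le C\varrho^{-1},\qquad|X|\le C\varrho^{1-p}. \]
We can write $X=\mathbb A\,DZ$ with $\mathbb A\coloneqq\int_0^1\partial A(D\Gamma+sDZ)\,ds$. This matrix is symmetric, and its eigenvalues are comparable to $(|DV|+|D\Gamma|)^{p-2}$, hence to $\varrho^{2-p}$.

For $\delta>0$, let $\tilde Z$ be the mollification of $Z$ at scale $\delta/2$. Let $\chi$ be a cut-off function with $\chi=0$ on $\{\varrho\le\delta\}$, $\chi=1$ on $\{\varrho\ge2\delta\}$ and $|D\chi|\le c/\delta$. Then $Z_\delta\coloneqq\chi Z+(1-\chi)\tilde Z$ satisfies $|DZ_\delta|\le C/\max\{\varrho,\delta\}$. Consequently, for $R>2\delta$ there is a number $b$ such that
\[ |Z_\delta-b|\le C\big(1+\log_+(R/\varrho)\big)\qquad\text{in }B_{2R}(0). \]
We test $\divo X=0$ with $\varphi(Z_\delta-b)$, where $\varphi$ is a standard cut-off function between $B_R(0)$ and $B_{2R}(0)$. Since $X\cdot DZ\ge0$, this gives
\begin{align*}
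\int_{B_R\cap\{\varrho>2\delta\}}X\cdot DZ\,dy&\le\frac C\delta\int_{B_{2R}\cap\{\varrho\le2\delta\}}\varrho^{1-p}\,dy+\frac CR\int_{B_{2R}}\varrho^{1-p}\Big(1+\log_+\frac R\varrho\Big)dy\\
&\le CR^{n-p}.
\end{align*}
Letting $\delta\to0$, we obtain $\int_{B_R}|DZ|^2\varrho^{2-p}\,dy\le CR^{n-p}$.

The weight $\varrho^{2-p}$ belongs to the Muckenhoupt class $A_2$. Thus $Z$ lies in the corresponding local weighted Sobolev space \cite{Kil}, and it is a weak solution of $\divo(\mathbb A\,DZ)=0$. The H\"older estimate and the weighted Poincar\'e inequality of Fabes, Kenig and Serapioni \cite{FKS} give some $\beta>0$ such that, for $\rho\le R/2$,
\[ \osc_{B_\rho}Z\le C\Big(\frac\rho R\Big)^\beta R\left(\frac{\int_{B_R}|DZ|^2\varrho^{2-p}\,dy}{\int_{B_R}\varrho^{2-p}\,dy}\right)^{1/2}\le C\Big(\frac\rho R\Big)^\beta . \]
Letting $R\to\infty$ shows that $Z$ is constant.

\textit{Step 4: Conclusion.}
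By Steps 2 and 3, as $r\to0$,
\[ (v)_{B_{r/2}(x)}-(v)_{B_r(x)}\to(\Gamma)_{B_{1/2}(0)}-(\Gamma)_{B_1(0)}=\kappa\log2 . \]
Moreover, $(v)_{B_r(x)}-m(x,r)=-\inf_{B_1(0)}v_r$ is bounded. Summing over dyadic radii, and using the monotonicity of $m(x,\cdot)$, we get $m(x,r)/\log(1/r)\to\kappa$. This is \eqref{lelong}. \qed

\subsection{Proof of Corollary \ref{cor.doub}}
Let $x\in\Omega\cap\supp\mu$. The lower bound in \eqref{KM}, applied at the points of $B_r(x)$, gives $\W_\mu(x;r,1)\le C\,m(x,r)$ for small $r$. The reverse inequality follows from \eqref{sc2}, because
\[ \sum_{i\le j}\omega_i^*\le c\sum_{i\le j}\omega_i\le c\,\W_\mu(x;r_j,1). \]
If $v(x)<\infty$, both quantities stay between two positive constants, so $x\in E$ and $h_*(x)=1$. If $v(x)=\infty$, the doubling condition shows that, for every $\lambda>0$, $\cT(x,\lambda)$ is finite exactly when $x\in E$. Thus $h_*=\chi_E$ holds $\mu$-a.e., and Theorem \ref{main.thm} applies. \qed

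\end{document}
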